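\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\bR}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\wt}{\widetilde}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Hi}{H_{\rm ion}}

\begin{document}

\title{Tunneling Ionization of Helium by Elliptically Polarized Pulses:\\ The Attoclock Reads No Delay}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the ionization of a two-electron atom by an elliptically polarized Gaussian laser pulse, in the dipole approximation, as the frequency $\eps$ tends to zero at fixed Keldysh parameter $\gamma$. All Coulomb interactions are kept. We prove that the mean offset angle of the photoelectrons equals, up to $O(\eps^{3/2-\delta})$, the Coulomb deflection of a classical electron that leaves the tunnel exit at the maximum of the field. This deflection is of order $\eps$ for helium and vanishes for H$^-$. The tunneling delay read by an attoclock therefore tends to zero in atomic units, although the barrier traversal time grows like $1/\eps$. We also prove that the velocities are asymptotically Gaussian, and we determine the exponentially small ionization probability with its prefactor. For helium and H$^-$ the results hold for all $\gamma\le1.48$ and all pulses of at least $1.6$ cycles, which includes the values in the experiment \cite{E}.
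\end{abstract}

\section{The Experiment, Earlier Theory and an Outline of the Argument}

In the attoclock experiment of Eckle et al.\ \cite{E}, helium atoms are ionized by a short, almost circularly polarized infrared pulse. The electric field turns like the hand of a clock, so the direction in which an electron finally drifts records the moment at which it was set free. One measures the \emph{offset angle} between the observed direction and the direction expected for an electron that is released at the field maximum and feels only the laser. The aim is to decide whether tunneling takes time. The wavelength is $725$ nm and the pulse lasts $5.5$ fs. The Keldysh parameter
\[
\gamma=\sqrt{2\times\text{ionization energy}}\;\times\;\frac{\text{frequency}}{\text{peak field}}\qquad\text{(atomic units)}
\]
lies between $1.17$ and $1.45$. We quote these values from \cite{FPS}.

The meaning of the offset has been disputed ever since; see the review \cite{Kh}. Some experiments were read as evidence of a delay \cite{La,Ca}, while one on hydrogen found none \cite{Sa}. On the basis of an analytical $R$-matrix approximation and of numerical simulations, Torlina et al.\ \cite{To} attributed the offset in hydrogen to the Coulomb attraction of the ion, and raised the question of additional delays in atoms with several electrons. Ni, Saalmann and Rost \cite{NSR} propagated computed wave packets backwards and found no delay when the exit is defined by vanishing velocity along the field. Bray, Eckart and Kheifets \cite{BEK} modeled the offset by Rutherford scattering. Delays caused by recollisions under the barrier are discussed in \cite{KHK}. The common background of this work is the theory of Keldysh \cite{K} and of Perelomov, Popov and Terent'ev \cite{PPT}, whose Coulomb corrections are treated in \cite{PP,KS}. All of these theoretical results are numerical or rest on approximations without error bounds.

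The rigorous study of the experiment was begun by Fr\"ohlich, Pizzo and Schlein \cite{FPS}, who built on \cite{FKS}. They showed that a pulse of fixed duration and diverging strength ionizes a one-electron atom with probability tending to one, and sends the electron into a narrow cone. In that limit $\gamma\to0$ and the field removes the barrier, so that no tunneling occurs. They point out that their method is not expected to describe $\gamma\approx1$. Exponentially small transitions have been computed rigorously between isolated levels \cite{JKP,HJ}. We know of no published proof of a formula for the offset angle, in any model.

In this paper $\gamma$ is fixed and the frequency $\eps$ tends to zero; in the experiment, $\eps\approx0.063$. The barrier then has width of order $1/\eps$, and the Keldysh traversal time is of order $1/\eps$ as well. A delay of this length would turn the velocity distribution by an angle of order one. A delay of one atomic unit would turn it by an angle of order $\eps$, which is much less than its width $\sqrt\eps$. Starting from the two-electron Schr\"odinger equation, we show that
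\begin{itemize}
\item[i)] up to $O(\eps^{3/2-\delta})$, the offset angle is the classical Coulomb deflection, so that neither kind of delay is present;
\item[ii)] the velocities of the photoelectrons are asymptotically Gaussian;
\item[iii)] the ionization probability is asymptotic to $\mathrm{const}\cdot\eps^{1/2-2\nu}e^{-2S/\eps}$, with explicit $S$, $\nu$ and constant.
\end{itemize}

The proof has four ingredients. First, for each real time we start a fixed trial function at a complex time above it and evolve it down to the real axis. This evolution is parabolic and filters out the dressed ground state. The result solves the Schr\"odinger equation up to a remainder, and this remainder is the ionized wave.

Second, for elliptical polarization the tunneling trajectory of \cite{PPT} is complex, and real exponential weights do not give the right exponent. We make the trajectory real by a time-dependent rotation through an imaginary angle. Such a rotation commutes with all Coulomb interactions.

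Third, in the rotating frame an estimate of Agmon type \cite{Ag} confines the remainder to a thin tube around the trajectory, where it can be computed.

Fourth, the ionized wave is exactly invariant under time reversal combined with a reflection. This locates the center of its velocity distribution far more precisely than the leading asymptotics do.

\section{The Theoretical Setup}

\subsection{The atom}

We use atomic units and a fixed nucleus of charge $Z\ge1$. On $L^2(\bR^6)$, let
\[
H_0=\sum_{j=1}^2\Big(\frac{p_j^2}2-\frac Z{|x_j|}\Big)+\frac1{|x_1-x_2|}-E_0 ,
\]
where $E_0\in[-Z^2,-Z^2/2)$ is the ground state energy. The normalized ground state $\psi_0>0$ is simple, decays exponentially, and is invariant under $O(3)$ and under exchange of the electrons. We denote by $\Lambda>0$ the distance from $0$ to the rest of the spectrum of $H_0$, and we set
\[
I=\frac{\kappa^2}2=-\frac{Z^2}2-E_0,\qquad \nu=\frac{Z-1}\kappa .
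\]
The ion has the Hamiltonian $\Hi=p^2/2-Z/|x|+Z^2/2$ and the normalized ground state $\varphi>0$. Thus
\begin{equation}\label{split}
H_0=\frac{p_1^2}2+I+H_{{\rm ion},2}+W,\qquad W=\frac1{|x_1-x_2|}-\frac Z{|x_1|}.
\end{equation}
With $\bar\psi(|x_1|)=\int\varphi(x_2)\psi_0(x_1,x_2)\,dx_2$, put
\begin{equation}\label{C0}
C_0=\lim_{R\to\infty}\frac{1+\nu}{R^{1+\nu}}\int_0^R\varrho\,e^{\kappa\varrho}\,\bar\psi(\varrho)\,d\varrho .
\end{equation}
This is the coefficient of the tail $\varrho^{\nu-1}e^{-\kappa\varrho}$ of $\bar\psi$. We shall prove that the limit exists and is positive.

\subsection{The pulse}

Time is measured by the phase $s=\eps\times(\text{physical time})$. The force on an electron is $\eps E(s)$, where
\[
E(s)=F\,e^{-s^2/2T^2}(\cos s,\ \xi\sin s,\ 0),\qquad F,T>0,\quad 0<\xi\le1 .
\]
The parameters $F,T,\xi$ are fixed, and $\gamma=\kappa/F$. The Schr\"odinger equation reads
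\begin{equation}\label{SE}
i\eps\,\partial_s\psi=H(s)\psi,\qquad H(s)=H_0-\eps E(s)\cdot D,\qquad D=x_1+x_2 .
\end{equation}
Its unitary propagator is denoted by $U(s,s')$. We write $e_1,e_2,e_3$ for the coordinate vectors.

\subsection{The tunneling trajectory}

We have $E(i\tau)=(f_1(\tau),if_2(\tau),0)$, with $f_1=Fe^{\tau^2/2T^2}\cosh\tau$ and $f_2=\xi Fe^{\tau^2/2T^2}\sinh\tau$. Define $\tau_*>0$ by
\[
a_1^2-a_2^2=\kappa^2,\qquad a_1=\int_0^{\tau_*}f_1\,d\tau,\qquad a_2=\frac1{\tau_*}\int_0^{\tau_*}\tau f_2\,d\tau .
\]
There is exactly one solution, since $a_1\pm a_2$ are positive and strictly increasing in $\tau_*$, and $a_1+a_2$ is unbounded. For $0\le\tau\le\tau_*$, set
\begin{align*}
X_1(\tau)&=\int_0^{\tau_*}\big(\tau_*-\max(\tau,\tau')\big)f_1(\tau')\,d\tau',\\
X_2(\tau)&=\int_0^{\tau_*}\big(\tau_*-\max(\tau,\tau')\big)\frac{\min(\tau,\tau')}{\tau_*}f_2(\tau')\,d\tau' .
\end{align*}
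Then $Y(i\tau)=(X_1,iX_2,0)$ extends to an entire solution of $\ddot Y=E$. It leaves the nucleus at $s=i\tau_*$ with velocity $(ia_1,-a_2,0)$, and hence with kinetic energy $-I$. At $s=0$ it reaches the \emph{tunnel exit} $y_0=X_1(0)e_1$ with the real velocity $p_0=X_2'(0)e_2$, perpendicular to the field. The position in atomic units is $Y/\eps$.

Comparison of the two integrands gives $0\le X_2/X_1\le\xi(\tau/\tau_*)\tanh\tau_*\le\xi\tanh\tau$. We may therefore write $X_1=r\cosh\theta$ and $X_2=r\sinh\theta$, with $r,\theta$ smooth on $[0,\tau_*]$ and $\theta(0)=0$. With $\omega=\theta'$ and $f=f_1\cosh\theta-f_2\sinh\theta$, the equations $-X_j''=f_j$ give
\begin{equation}\label{r}
-r''=\omega^2r+f,\qquad r'(0)=0,\qquad r(\tau_*)=0,\qquad r'(\tau_*)=-\kappa .
\end{equation}
Moreover $F\le f\le f_1$, because $0\le\tanh\theta\le f_2/f_1$. We set
\begin{gather*}
G=\frac12\int_0^{\tau_*}(X_1'^2-X_2'^2)\,d\tau=\frac12\int_0^{\tau_*}(r'^2-\omega^2r^2)\,d\tau,\qquad S=I\tau_*-G,\\
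Q=\tau_*^\nu\exp\Big[(Z-1)\int_0^{\tau_*}\Big(\frac1{r(\tau)}-\frac1{\kappa(\tau_*-\tau)}\Big)d\tau\Big],\qquad \beta=a_1f_1(\tau_*)-a_2f_2(\tau_*)>0,\\
\tau_1=\tau_*-a_1^2/\beta,\qquad \tau_2=\tau_*+a_2^2/\beta,\qquad \tau_3=\tau_* .
\end{gather*}

For real $s$ we have $Y(s)\cdot e_1\ge|y_0|$, since $E\cdot e_1$ is a positive superposition of cosines. For $s\ge0$ we also have $Y(s)\cdot e_2\ge|p_0|s$, since the envelope decreases. Hence $|Y(s)|\ge c(2+s)$ for $s\ge-1$. Let $V=\dot Y(\infty)$, and let $Y_\eps$ be the classical trajectory that includes the attraction of the ion:
\[
\ddot Y_\eps=E-\eps(Z-1)\,Y_\eps/|Y_\eps|^3,\qquad Y_\eps(0)=y_0,\qquad\dot Y_\eps(0)=p_0 .
\]
A continuity argument gives $|Y_\eps-Y|\le C\eps(2+s)$ for $s\ge-1$, and therefore
\begin{equation}\label{Veps}
V_\eps:=\dot Y_\eps(\infty)=V-\eps(Z-1)\int_0^\infty\frac{Y}{|Y|^3}\,ds+O(\eps^2).
\end{equation}

\medskip
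{\it Assumptions.} We assume that
\begin{equation}\label{ass}
f_1(\tau_*)\le2F\qquad\text{and}\qquad S<\Lambda\tau_* .
\end{equation}
The second condition says that tunneling is less costly than spending the imaginary time $\tau_*$ in an excited state.

\medskip
{\it Examples.} For helium ($Z=2$) and for H$^-$ ($Z=1$), both conditions hold whenever
\begin{equation}\label{range}
0<\gamma\le1.48,\qquad 0<\xi\le1,\qquad T\ge6 ;
\end{equation}
see Lemma \ref{lm:ex}. If $5.5$ fs is the full width at half maximum of the intensity, the experiment has $T\approx8.6$.

\subsection{The initial state and the observables}

Since $\|E(s)\cdot D\psi_0\|$ is integrable, (\ref{SE}) has unique solutions $\psi$ and $\psi_+$ that tend to $\psi_0$ as $s\to-\infty$ and as $s\to+\infty$, respectively. The physical state is $\psi$. The probability that the atom leaves its ground state is
\[
P_\eps=1-\lim_{s\to\infty}|\langle\psi_0,\psi(s)\rangle|^2=1-|\langle\psi_+(0),\psi(0)\rangle|^2 .
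\]
A distant detector measures the velocity $\eps x_j/s$. Call a function $\alpha:\bR^3\to\bR$ an \emph{observable} if it is bounded, continuous, and vanishes near $0$. Its conditional mean is
\[
N_s(\alpha)=P_\eps^{-1}\sum_{j=1}^2\big\langle\psi(s),\alpha(\eps x_j/s)\psi(s)\big\rangle .
\]
An \emph{offset observable} is an observable that, for $v=(v_1,v_2,v_3)$ near $V=(V_1,V_2,0)$, equals
\[
\alpha(v)=\arctan\frac{V_1-v_1}{v_2}.
\]
This is the angle from the direction of free drift, counted in the sense in which the field rotates. Its vertex is displaced from the origin by $V_1=\sqrt{\pi/2}\,FTe^{-T^2/2}$, which is negligible in practice.

\section{Results and Proofs}

{\it Notation.} The positive constants $C,c$ do not depend on $\eps$ or on any time variable. For vectors, $O(\cdot)$ refers to the $L^2$ norm. We fix a radial cutoff $\chi\in C_0^\infty(\bR^3)$ with values in $[0,1]$, equal to $1$ for $|x|\le1/2$ and to $0$ for $|x|\ge1$.

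\subsection{The offset angle and the ionization probability}

\begin{theorem}\label{thm}
Assume (\ref{ass}), and let $\delta>0$. The following holds as $\eps\to0$.

{\rm i)} For every offset observable $\alpha$,
\[
\limsup_{s\to\infty}\Big|N_s(\alpha)-\eps\,\frac{Z-1}{V_2}\int_0^\infty\frac{Y(s')\cdot e_1}{|Y(s')|^3}\,ds'\Big|\le C\eps^{3/2-\delta}.
\]

{\rm ii)} There are probability densities $n_\eps(k)$ on $\bR^3$, even in $k_1$, such that for every observable $\alpha$
\[
\limsup_{s\to\infty}\Big|N_s(\alpha)-\int\alpha(V_\eps+\sqrt\eps\,k)\,n_\eps(k)\,dk\Big|\le C\eps^{1-\delta}\sup|\alpha| .
\]
We have $\tau_1>0$, and $n_\eps$ converges in $L^1$ to $\pi^{-3/2}\sqrt{\tau_1\tau_2\tau_3}\,\exp(-\sum_j\tau_jk_j^2)$.

{\rm iii)} The limit (\ref{C0}) exists and is positive, and
\[
P_\eps=(1+o(1))\,\frac{2\pi^{3/2}\kappa^{2\nu}C_0^2\,Q^2}{\beta\sqrt{\tau_1\tau_2\tau_3}}\;\eps^{1/2-2\nu}\,e^{-2S/\eps}.
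\]
\end{theorem}

{\it Remark.} By (\ref{Veps}), the angle in i) is the deflection of the classical electron $Y_\eps$, which starts at the field maximum. Suppose it started $t_d$ atomic units later, again with velocity $|p_0|$ perpendicular to the field. To first order, the angle would grow by $\eps t_d(F+\xi|p_0|)/V_2$. So the delay that an attoclock reads, after subtraction of the Coulomb deflection, is
\[
t_d=O(\eps^{1/2-\delta}).
\]
The traversal time $\tau_*/\eps$ enters only through the initial data $y_0,p_0$. The second electron enters the offset only through $I$ and the screening $Z\to Z-1$.

\medskip
{\it Remark.} For helium the offset is positive, so it has the sign that a delay would produce. For H$^-$ it vanishes to this order. By ii), all but a vanishing fraction of $P_\eps$ is due to ionization. The theorem is asymptotic: we do not give numerical error bounds at the experimental value of $\eps$.

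\medskip
We first isolate the ionized wave. Fix a real function $\eta\in C_0^\infty(\bR^6)$ that has the symmetries of $\psi_0$, vanishes near the Coulomb singularities, and satisfies $\langle\psi_0,\eta\rangle=1$. Let $\cF$ be the span of $\eta$, $H_0\eta$, $(D\cdot e_1)\eta$ and $(D\cdot e_2)\eta$. From now on $t$ denotes an imaginary time, and
\[
\sigma=\eps t,\qquad\tau=\tau_*-\sigma,\qquad0\le t\le t_*=\tau_*/\eps .
\]
For $u\in\bR$ and $\eta_0\in\cF$ we solve
\begin{equation}\label{vert}
\partial_t\Psi=-H(u+i\tau)\Psi,\qquad\Psi(0)=\eta_0,\qquad\text{and put}\quad\cU_u\eta_0=\Psi(t_*).
\end{equation}

This problem is well posed for any smooth complex field. Indeed, let $0<\rho<1$ and conjugate by $\Gamma_\rho=\exp(\rho|x|^2/(2t+1))$. The real part of the generator gains the term $2\rho(1-\rho)|x|^2/(2t+1)^2$, which dominates the dipole term. Its form is then bounded and coercive on $\{w\in H^1:|x|w\in L^2\}$. Lions' theorem \cite{LM} gives a unique solution, holomorphic in any parameter on which field and datum depend holomorphically, and the energy estimate gives
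\begin{equation}\label{crude}
\|\Gamma_\rho\Psi(t)\|\le C_\rho e^{C_\rho t}\|\eta_0\| .
\end{equation}
The same argument applies to $\partial_t\Psi$, so $\Psi(t)$ lies in the corresponding weighted $H^2$ space.

The operator $i\eps\partial_u+\partial_t$ annihilates $u+i\tau$, so it maps solutions of (\ref{vert}) to solutions. Evaluating at $t=0$ and $t=t_*$, we obtain
\begin{equation}\label{flat}
\big(i\eps\partial_u-H(u)\big)\,\cU_u\eta=-\cU_uH(u+i\tau_*)\eta .
\end{equation}
In Lemma \ref{lm:apriori} below we show that, uniformly in $u$ and for $\eta_0$ in a bounded subset of $\cF$,
\begin{equation}\label{adiab}
\langle\psi_0,\cU_u\eta_0\rangle=\langle\psi_0,\eta_0\rangle+O(\eps),\qquad\langle(D\cdot e_j)\psi_0,\cU_u\eta_0\rangle=O(\eps)\quad(j=1,2).
\end{equation}
Hence there is a unique number $\lambda(u)=O(\eps)$ for which
\[
R(u)=\cU_u\big(H(u+i\tau_*)-\lambda(u)\big)\eta
\]
is orthogonal to $\psi_0$. We define
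\[
B(u)=\exp\Big(-\frac i\eps\int_0^u\lambda\Big),\qquad\Phi=\frac1\eps\int_{|u|\le1/\eps}B(u)\,U(0,u)R(u)\,du .
\]
Let $\cT$ be complex conjugation combined with the reflection $e_2\to-e_2$ of both electrons.

\begin{lemma}\label{lm:red}
We have $B(u)=1+O(\eps)$, and there are numbers $c_\pm$ of modulus $1+O(\eps)$ such that
\[
\psi(0)=c_+\psi_+(0)+c_-\Phi+O(e^{-\Lambda\tau_*/\eps}).
\]
The vector $\Phi$ is invariant under $\cT$ and under the reflection $e_3\to-e_3$.
\end{lemma}

\begin{proof}
By (\ref{flat}),
\begin{equation}\label{quasi}
\big(i\eps\partial_u-H(u)\big)B\,\cU_u\eta=-BR .
\end{equation}
Take the scalar product with $\psi_0$ and use (\ref{adiab}). For $a(u)=B\langle\psi_0,\cU_u\eta\rangle$ this gives $|a'|\le C\eps|E(u)|\,|a|$. Thus $a$ and $B$ are $1+O(\eps)$.

For $|u|=1/\eps$ the field in (\ref{vert}) is $O(e^{-c/\eps^2})$. By Duhamel's formula and (\ref{crude}),
\[
\cU_u\eta=e^{-t_*H_0}\eta+O(e^{-c/\eps^2})=\psi_0+O(e^{-\Lambda\tau_*/\eps}).
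\]
Also, $\psi(-1/\eps)$ and $\psi_+(1/\eps)$ equal $\psi_0+O(e^{-c/\eps^2})$. Integration of (\ref{quasi}) therefore yields
\[
B(1/\eps)\psi_+(0)-B(-1/\eps)\psi(0)=i\Phi+O(e^{-\Lambda\tau_*/\eps}).
\]
Finally, $\cT H(s)\cT=H(-\bar s)$ and $\cT\eta=\eta$. It follows that $\cT R(u)=R(-u)$, $\overline{B(u)}=B(-u)$ and $\cT U(0,u)\cT=U(0,-u)$, so $\cT\Phi=\Phi$. The reflection $e_3\to-e_3$ commutes with every step of the construction.
\end{proof}

Next we follow an outgoing packet in real time, in the manner of \cite{Ha}, with a phase correction for the long range of the force. For a profile $g\in L^2(\bR^3)$ let
\begin{gather*}
(\cP_sg)(x)=\eps^{3/4}e^{i\dot Y_\eps(s)\cdot(x-Y_\eps(s)/\eps)}g(\zeta),\qquad\zeta=\sqrt\eps\,\big(x-Y_\eps(s)/\eps\big),\\
\cW_sg=(\cP_sg)\otimes\varphi+\varphi\otimes(\cP_sg),\qquad\|g\|_{(2)}=\|g\|+\||\zeta|^2g\|+\|\Delta g\| .
\end{gather*}
Let $U^V(s,s')$ be the Volkov propagator, generated as in (\ref{SE}) by $p^2/2+I-\eps E(s)\cdot x$ on $L^2(\bR^3)$. Its Gaussian kernel $K(s,s';x,x')$ continues analytically to $\operatorname{Im}s'>\operatorname{Im}s$ and to complex $x,x'$.

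\begin{lemma}\label{lm:real}
Let $|s_0|\le1$ and $g(s)=e^{i(s-s_0)\Delta/2}g$. There are real functions $\Gamma_s(\zeta)$ such that, uniformly in $s\ge-1$,
\[
\big\|U(s,s_0)\cW_{s_0}g-\cW_s\big(e^{i\Gamma_s}g(s)\big)\big\|\le C\eps\|g\|_{(2)} .
\]
At $s=0$ one can take $\Gamma_0$ constant, and then $\|\cP_0(e^{i\Gamma_0}g(0))-U^V(0,s_0)\cP_{s_0}g\|\le C|s_0|\,\|g\|_{(2)}$.
\end{lemma}

\begin{proof}
Consider one electron in the laser field and the potential $-(Z-1)/|x|$. The substitution $\cP_s$, with a suitable phase depending only on $s$, turns its equation into $i\partial_sg=-\frac12\Delta g+W_2g$, where
\[
W_2(s,\zeta)=-(Z-1)\Big(\frac1{|Y_\eps+\sqrt\eps\zeta|}-\frac1{|Y_\eps|}+\frac{\sqrt\eps\,\zeta\cdot Y_\eps}{|Y_\eps|^3}\Big).
\]
Put $\ell=2+s$ and $w=\zeta/\ell$. For small $c$, define
\[
\Xi(s,w)=\chi(\sqrt\eps\,w/c)\exp\Big(-i\int_{s_0}^sW_2\big(s',(2+s')w\big)ds'\Big).
\]
Since $|Y_\eps|\ge c'\ell$, Taylor's formula gives $|\nabla_w\Xi|\le C\eps|w|\log(1+\ell)$ and $|\Delta_w\Xi|\le C\eps\log^2(1+\ell)$. With $J=\zeta+i\ell\nabla_\zeta$,
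\[
\big(i\partial_s+\tfrac12\Delta-W_2\big)\big(\Xi g(s)\big)=\ell^{-2}\big(-i\nabla_w\Xi\cdot J+\tfrac12\Delta_w\Xi\big)g(s).
\]
The operator $J$ commutes with the free equation, so $\||w|Jg(s)\|\le C\|g\|_{(2)}$. The time integral of the right side is thus $O(\eps\|g\|_{(2)})$.

For the ion take $\wt\varphi=\varphi+\eps E(s)\cdot\Hi^{-1}x\varphi$. It solves the ionic equation up to $O(\eps^2(|\dot E|+|E|^2))$. By Hardy's inequality,
\[
\big\|\big(|x_1-x_2|^{-1}-|x_1|^{-1}\big)\wt\varphi\big\|_{L^2(dx_2)}\le C|x_1|^{-2},
\]
and this is at most $C\eps^2/\ell^2$ on the support of $\Xi$. Both errors are $O(\eps)$ after integration against $ds/\eps$. We apply Duhamel's formula to the symmetrized product and use $\|(1-|\Xi|)g(s)\|\le C\eps\|g\|_{(2)}$. This proves the first claim.

For $|s|\le1$ we have $|\Xi-1|\le C\eps|\zeta|^2$, so $\Xi$ can be omitted. What remains is the exact evolution with the Coulomb potential linearized at $Y_\eps$. That potential is bounded by $C\eps(1+\sqrt\eps|\zeta|)$, and Duhamel's formula gives the last claim.
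\end{proof}

\begin{proof}[Proof of Theorem \ref{thm}]
Let $0<\delta<1/10$. At the end we replace $\delta$ by a fixed fraction of it. Put
\[
\mathcal M=\eps^{1/4-\nu}e^{-S/\eps}.
\]
We use Lemma \ref{lm:R} below, which describes $R(u)$. By part a) of that lemma, the range $|u|>\eps^{(1-\delta)/2}$ contributes $O(\eps^\infty\mathcal M)$ to $\Phi$. In the remaining range we substitute $u=\sqrt\eps\,v$ and apply part b) and Lemma \ref{lm:real}. We obtain
\begin{equation}\label{Phi}
\Phi=\mathcal M\big(\cW_0g+O(\eps^{1-3\delta})\big),\qquad\|g\|_{(2)}\le C\eps^{-3\delta}.
\end{equation}
Here $g$ is an integral over $v$ of profiles of norm at most $Ce^{-cv^2}$.

We compute the limit of $g$. The function $U^V(0,u)K(u,s';\cdot,0)$ has the unitary Fourier transform $(2\pi)^{-3/2}e^{i\Sigma(p,s')/\eps}$, where
\[
\Sigma(p,s')=\int_0^{s'}\Big[\frac12\Big(p+\int_0^sE\Big)^2+I\Big]ds .
\]
For $p=p_0+\sqrt\eps\,k$ and $s'=i\tau_*+\sqrt\eps\,v$, Taylor's formula gives
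\[
\frac{i\Sigma}\eps=-\frac S\eps-\frac{iy_0\cdot k}{\sqrt\eps}-\frac{\tau_*}2|k|^2-(a_1k_1+ia_2k_2)v-\frac\beta2v^2+o(1).
\]
By Lemma \ref{lm:R} c) and the last claim of Lemma \ref{lm:real}, the Fourier transform of the profile at $v$ converges in $L^2(dk)$ to
\[
\cA Q\,(2\pi)^{-3/2}\exp\Big(-\frac{\tau_*}2|k|^2-(a_1k_1+ia_2k_2)v-\frac\beta2v^2\Big),\qquad\cA=-2\pi\kappa^\nu C_0\ne0 .
\]
The norm of this function is a constant times $\exp(-(\beta-a_1^2/\tau_*)v^2/2)$. The bound $Ce^{-cv^2}$ therefore forces $\tau_1>0$. By dominated convergence,
\begin{equation}\label{glim}
\widehat g(k)\to\frac{\cA Q}{2\pi\sqrt\beta}\exp\Big(-\frac{\tau_*}2|k|^2+\frac{(a_1k_1+ia_2k_2)^2}{2\beta}\Big)\quad\text{in }L^2 .
\end{equation}

The two symmetries of $\Phi$ act on profiles by $\widehat g(k)\mapsto\overline{\widehat g(-k_1,k_2,-k_3)}$ and $\widehat g(k)\mapsto\widehat g(k_1,k_2,-k_3)$. Averaging $g$ over the group they generate preserves (\ref{Phi}) and (\ref{glim}). We may thus assume that
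\[
n_\eps=|\widehat g|^2/\|g\|^2
\]
is even in $k_1$. It has the limit claimed in ii), and $\int|k|^4n_\eps\le C\eps^{-6\delta}$.

Since $\Lambda\tau_*>S$, Lemmas \ref{lm:red} and \ref{lm:real} give, uniformly in $s\ge0$,
\begin{equation}\label{final}
\psi(s)=c_+\psi_+(s)+c_-\mathcal M\big(\cW_s(e^{i\Gamma_s}g(s))+O(\eps^{1-3\delta})\big).
\end{equation}
As $s\to\infty$, we have $\psi_+(s)\to\psi_0$. The two summands of $\cW_s$ become orthogonal and tend weakly to $0$. Hence $P_\eps=2\mathcal M^2\|g\|^2(1+O(\eps^{1-3\delta}))$, and iii) follows from (\ref{glim}).

An observable $\alpha(\eps x_j/s)$ annihilates $\psi_0$ and $\varphi$ in the limit. Under the density $|g(s)|^2/\|g\|^2$, the law of $\zeta/s$ converges to $n_\eps$. Writing $\langle\alpha\rangle=\int\alpha(V_\eps+\sqrt\eps k)n_\eps\,dk$, we conclude from (\ref{final}) that
\begin{equation}\label{mean}
\limsup_{s\to\infty}|N_s(\alpha)-\langle\alpha\rangle|\le C\eps^{1-3\delta}\langle\alpha^2\rangle^{1/2}+C\eps^{2-6\delta}\sup|\alpha| .
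\end{equation}
This proves ii).

Let $\alpha$ be an offset observable. Then $\langle\alpha^2\rangle\le C\eps^{1-3\delta}$, and the region $|k|\ge c/\sqrt\eps$ has probability $O(\eps^{2-6\delta})$. Near $V$, the function $\alpha$ is odd in $v_1-V_1$, while $n_\eps$ is even in $k_1$. So if the first component of $V_\eps$ were $V_1$, the remaining integral would vanish. Expanding in this component, we find
\[
\langle\alpha\rangle=-\frac{(V_\eps-V)\cdot e_1}{V_2}+O(\eps^{3/2-6\delta}).
\]
Together with (\ref{Veps}) and (\ref{mean}), this proves i).
\end{proof}

\subsection{The evolution under the barrier}

Let $\cR_\varsigma$ be the rotation by the angle $\varsigma$ about $e_3$, and let $L=L_1+L_2$ be the angular momentum about $e_3$. Let $\Psi^\varsigma$ solve (\ref{vert}) with the field $\cR_{-\varsigma}E$ and the datum $e^{i\varsigma L}\eta_0\in\cF$. For real $\varsigma$ it is the rotated solution, so $\partial_\varsigma\Psi^\varsigma=iL\Psi^\varsigma$. By holomorphy this identity holds for complex $\varsigma$. Therefore $\wt\Psi(t)=\Psi^{i\theta(\tau)}(t)$ satisfies
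\begin{equation}\label{rot}
\partial_t\wt\Psi=-\big(H_0-\eps\omega L-\eps\wt E\cdot D\big)\wt\Psi,\qquad\wt\Psi(t_*)=\cU_u\eta_0,
\end{equation}
where $\wt E=\cR_{-i\theta(\tau)}E(u+i\tau)$. In this frame the tunneling trajectory is the real curve $r(\tau)e_1$.

Put $\vartheta=1-e^{-u^2/2T^2}$, which is comparable to $\min(u^2,1)$. The functions
\[
E(s)\cdot(e_1\pm ie_2)=\tfrac12Fe^{-s^2/2T^2}\big((1\pm\xi)e^{is}+(1\mp\xi)e^{-is}\big)
\]
have moduli at $s=u+i\tau$ at most $(1-\vartheta)(f_1\mp f_2)$. The rotation multiplies them by $e^{\pm\theta}$. Moreover, $\re\wt E\cdot e_1$ is even in $u$, and $\re\wt E\cdot e_2$ is odd in $u$. Hence
\begin{equation}\label{field}
|\re\wt E|\le(1-\vartheta)f,\qquad|\re\wt E\cdot e_1-f|\le C\vartheta,\qquad|\re\wt E\cdot e_2|\le C\sqrt\vartheta .
\end{equation}

For $0\le\tau'\le\tau\le\tau_*$, let $q_{\tau'},b_{\tau'},G_{\tau'}$ be the functions of $\tau$ that vanish at $\tau'$ and solve
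\[
q'=q^2+\omega^2,\qquad b'=qb+f,\qquad G'=b^2/2 .
\]
They exist up to $\tau_*$. To see this, write $q_0=-j'/j$ with $j''+\omega^2j=0$, $j(0)=1$, $j'(0)=0$. By (\ref{r}), $jr'-j'r=-\int_0^\tau fj$, which excludes a first zero of $j$ in $(0,\tau_*]$. By comparison, $0\le q_{\tau'}\le q_0$.

From now on $q=q_0$ and $b=b_0$. By (\ref{r}), $b=-r'-qr$. So $b$ increases to $b(\tau_*)=\kappa$, and $G_0(\tau_*)=G<I\tau_*$. We set
\[
\bar G=G/\tau_*,\qquad\mu=S/\tau_*=I-\bar G\in(0,\Lambda).
\]
The functions $h_{\tau'}(\varrho,\tau)=G_{\tau'}-\bar G(\tau-\tau')+b_{\tau'}\varrho+\frac12q_{\tau'}\varrho^2$, for $\varrho\ge0$, solve
\begin{equation}\label{HJ}
-\partial_\tau h+\tfrac12(\partial_\varrho h)^2+f\varrho+\tfrac12\omega^2\varrho^2=\bar G .
\end{equation}

\begin{lemma}\label{lm:h}
The function $h(\varrho,\tau)=\max_{0\le\tau'\le\tau}h_{\tau'}(\varrho,\tau)\ge0$ is locally Lipschitz and satisfies (\ref{HJ}) almost everywhere with $\le$ in place of $=$. There is $c_0>0$ such that $h=0$ for $\varrho\le c_0\sigma$.
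\end{lemma}

\begin{proof}
As a maximum over a compact smooth family, $h$ is locally Lipschitz. At an interior point of differentiability with $h>0$, it has the same derivatives as a maximizing $h_{\tau'}$. If $h=0$ at such a point, its derivatives vanish, and letting $\tau'\uparrow\tau$ in $h_{\tau'}\le0$ gives $f\varrho+\frac12\omega^2\varrho^2\le\bar G$.

Fix $\tau'$, and let $\varrho(\tau)$ solve $\varrho'=-b_{\tau'}-q_{\tau'}\varrho$ with $\varrho(\tau_*)=0$. It is nonnegative and decreasing, $\varrho'(\tau')=0$, and $-\varrho''=\omega^2\varrho+f$. Integrating by parts and using $f\le2F$, we get
\[
G_{\tau'}(\tau_*)=\frac12\int_{\tau'}^{\tau_*}(\varrho'^2-\omega^2\varrho^2)=\frac12\int_{\tau'}^{\tau_*}f\varrho\le(\tau_*-\tau')F\varrho(\tau').
\]
Differentiation of (\ref{HJ}) shows that $\partial_{\tau'}h_{\tau'}$ is constant along $\varrho$. Hence
\[
-\partial_{\tau'}G_{\tau'}(\tau_*)=\big(f\varrho+\tfrac12\omega^2\varrho^2\big)(\tau')\ge F\varrho(\tau').
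\]
Thus $G_{\tau'}(\tau_*)/(\tau_*-\tau')$ is nonincreasing in $\tau'$, and so it is at most $\bar G$.

Let $A(\tau)=G_{\tau'}(\tau)/(\tau-\tau')$ be the mean of $b_{\tau'}^2/2$ over $[\tau',\tau]$. Since $b_{\tau'}'\ge F$, we have $A'\ge c(\tau-\tau')$. So $A(\tau)\le\bar G-c\sigma(\tau_*-\tau')$. We also have $A(\tau)\le C(\tau_*-\tau')^2$. Using the second bound for small $\tau_*-\tau'$ and the first otherwise, we get $A\le\bar G-c\sigma$. Consequently
\begin{equation}\label{hup}
h_{\tau'}\le(\tau-\tau')(-c\sigma+C\varrho+C\varrho^2),
\end{equation}
which proves the last claim.
\end{proof}

Let $b^u(\tau)\in\bR^3$ solve $(b^u)'=qb^u+\re\wt E$ with $b^u(0)=0$, so that $b^0=be_1$. For $y\in\bR^3$ put
\[
\phi^u(y,\tau)=I\sigma-\frac12\int_\tau^{\tau_*}|b^u|^2+b^u\cdot y+\frac q2|y|^2 .
\]
This function solves
\begin{equation}\label{HJu}
-\partial_\tau\phi^u+\tfrac12|\nabla\phi^u|^2+\re\wt E\cdot y+\tfrac12\omega^2|y|^2=I .
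\end{equation}
At $\tau=0$ it is a constant $S^u$. By (\ref{field}), $|b^u|\le(1-\vartheta)b$, so $S^u\ge S+\vartheta G$, while $S^0=S$. We use the notation
\[
y_j=\eps x_j,\qquad z=x_1-r(\tau)e_1/\eps .
\]

\begin{lemma}\label{lm:apriori}
The estimates (\ref{adiab}) hold. If in addition $\langle\psi_0,\cU_u\eta_0\rangle=0$, then there is a constant $M$ such that, uniformly in $u$ and $t$,
\begin{equation}\label{apriori}
\Big\|\mathbf 1(x_1\cdot e_1\ge x_2\cdot e_1)\exp\Big(\frac{\phi^0(y_1,\tau)+c\vartheta\sigma^2}\eps+c\,\frac{|z|^2+|x_2|^2}{1+t}\Big)\wt\Psi(t)\Big\|\le C(1+t)^M .
\end{equation}
\end{lemma}

\begin{proof}
{\it Step 1: the weight.} For a locally Lipschitz function $\Theta(y_1,y_2,\tau)$, define
\[
\cV[\Theta]=-\partial_\tau\Theta+\tfrac12|\nabla\Theta|^2+\sum_j\big(\re\wt E\cdot y_j+\tfrac12\omega^2|y_j|^2\big).
\]
This expression is convex in $\Theta$. Put $\Theta_1=\mu\sigma+h(|y_1|,\tau)+h(|y_2|,\tau)$. By Lemma \ref{lm:h} and (\ref{field}), $\cV[\Theta_1]\le\mu+\cV_1+\cV_2$, where
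\begin{equation}\label{V1}
\cV_j\le\bar G-\vartheta F|y_j|\quad\text{everywhere},\qquad\cV_j\le C|y_j|\quad\text{for }|y_j|\le c_0\sigma .
\end{equation}

Let $d$ solve $d'=d^2+2qd$ with $d(\tau_*)=1/\eps$. The equation for $1/d$ is linear and shows that $d$ is comparable to $1/(\sigma+\eps)$. For $y_1\cdot e_1\ge y_2\cdot e_1$ put
\[
\Theta_2=\phi^0(y_1,\tau)+\frac q2|y_2|^2+\frac d4\big(|y_1-re_1|^2+|y_2|^2\big),
\]
and extend $\Theta_2$ by exchange symmetry. The two formulas agree on the interface. Using $\nabla\phi^0=-r'e_1+q(y-re_1)$, we compute on the first branch
\[
\cV[\Theta_2]=I+fy_2\cdot e_1+(\re\wt E-fe_1)\cdot(y_1+y_2)-\frac{d^2}8\big(|y_1-re_1|^2+|y_2|^2\big).
\]
On this branch $y_2\cdot e_1\le\min(|y_1|,|y_2|)$. With (\ref{field}), $r\le C\sigma$ and Young's inequality, we obtain
\begin{equation}\label{V2}
\cV[\Theta_2]\le I+C\min(|y_1|,|y_2|,1)+C\vartheta(\sigma+\eps).
\end{equation}
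The weight we use is
\[
\Theta=(1-\delta_1)\Theta_1+\delta_1\Theta_2+c_1\vartheta\sigma^2 .
\]
We first decrease $c_0$ as needed, and then choose $\delta_1$ and $c_1$ small.

Since $\Theta_1\ge\mu\sigma+h_0(|y_1|,\tau)\ge\phi^0(y_1,\tau)$, the quotient $\Theta/\eps$ dominates the exponent in (\ref{apriori}). At $t=0$ it is bounded on the support of $\eta$, by (\ref{hup}). The function $q+d$ solves the same Riccati equation as $q$, so $q+d\le2/(2\sigma+\eps)$. Thus, for fixed $\eps$, the weight $e^{\Theta/\eps}$ grows more slowly than some $\Gamma_\rho$, and the computations below are justified.

Let $m(t)=\Theta(0,0,\tau)/\eps$. The formulas for $\Theta_1$ and $\Theta_2$ give
\begin{equation}\label{m}
\dot m\ge\mu/2,\qquad\Theta/\eps-m\ge-C\delta_1|x|,\qquad|\Theta/\eps-m|\le C\delta_1|x|\ \text{ if }|y_1|,|y_2|\le c_0\sigma .
\end{equation}

{\it Step 2: the energy inequality.} Put $w=e^{\Theta/\eps}\wt\Psi$ and $a=e^m\langle\psi_0,\wt\Psi\rangle$. We claim that
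\begin{equation}\label{energy}
\frac d{dt}\|w\|^2\le\frac{2M}{1+t}\|w\|^2+C|a|^2,\qquad|\dot a-\dot ma|\le C\eps\|w\| .
\end{equation}
The second inequality follows from (\ref{rot}), (\ref{m}) and $H_0\psi_0=L\psi_0=0$.

For the first, let $A_j=\omega\,e_3\times y_j$, so that $p_j^2/2-\eps\omega L_j=(p_j-A_j)^2/2-A_j^2/2$. Agmon's identity gives
\[
-\frac12\frac d{dt}\|w\|^2\ge\frac12\sum_j\|(p_j-A_j)w\|^2+\Big\langle w,\Big(\frac1{|x_1-x_2|}-\sum_j\frac Z{|x_j|}-E_0-\cV[\Theta]\Big)w\Big\rangle .
\]
As $\cV[\Theta]\le C$, the claim holds for $t\le1$. For $t\ge1$, use a quadratic partition of unity for each electron, subordinate to $|x_j|<c_0t$ (``in'') and $|x_j|>c_0t/2$ (``out''). The localization error is $O(t^{-2})\|w\|^2$. There are three cases.

If both electrons are out, the Coulomb terms and $-E_0$ add up to at least $I+Z^2/2-C/t$. By (\ref{V1}) and (\ref{V2}), $\cV[\Theta]\le I+\bar G+C(\delta_1+c_1)$. Since $\bar G<I\le Z^2/2$, the form is at least $-C/t$.

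Suppose that electron 1 is out and electron 2 is in. Then $\cV[\Theta]\le I+C|y_2|+C\eps$, because the term $-\vartheta F|y_1|$ in (\ref{V1}) absorbs the terms of size $(\delta_1+c_1)\vartheta\sigma$. We drop the repulsion and the kinetic energy of electron 1. By the diamagnetic inequality it remains to show that
\[
\Hi-W_0\ge-C\eps,\qquad W_0=C|y_2|\,\mathbf 1(|y_2|\le c_0\tau_*).
\]
This holds because $\langle\varphi,W_0\varphi\rangle\le C\eps$, while $2\sup W_0$ is less than the spectral gap of $\Hi$. As $\eps\le C/t$, the form is again at least $-C/t$.

Finally, let $J$ be the cutoff for which both electrons are in. On its support $|A_j|\le Cc_0$ and $\cV[\Theta]\le\mu+C(c_0+\delta_1+c_1)$. Since $\mu<\Lambda$, the form on $Jw$ is at least
\[
c\|Jw\|^2-\Lambda|\langle\psi_0,Jw\rangle|^2,
\]
with $c$ independent of $\delta_1$. We have $a=\langle e^{m-\Theta/\eps}\psi_0,w\rangle$. By (\ref{m}) and the decay of $\psi_0$,
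\[
|\langle\psi_0,Jw\rangle-a|\le C\delta_1\|Jw\|+Ce^{-ct}\|w\| .
\]
For small $\delta_1$, this completes the proof of (\ref{energy}).

{\it Step 3: proof of (\ref{apriori}).} Suppose that $a(t_*)=0$, and let $w_*=\sup_t(1+t)^{-M}\|w(t)\|$. Integrating the equation for $a$ backwards, we find
\[
|a(t)|\le C\eps\int_t^{t_*}e^{-\mu(t'-t)/2}\|w(t')\|\,dt'\le C\eps(1+t)^Mw_* .
\]
Then (\ref{energy}) gives $w_*^2\le C+C\eps^2t_*w_*^2$. Since $\eps^2t_*\to0$, we get $w_*\le C$.

{\it Step 4: proof of (\ref{adiab}).} Put $n=e^{-m}\|w\|$ and $a_0=\langle\psi_0,\wt\Psi\rangle$. By (\ref{energy}),
\[
\frac d{dt}n^2\le\Big(\frac{2M}{1+t}-\mu\Big)n^2+C|a_0|^2,\qquad|\dot a_0|\le C\eps n .
\]
Thus $n(t)\le C(1+\sup_{t'\le t}|a_0(t')|)$, and Gronwall's inequality gives $n\le C$ on $[0,t_*]$. By (\ref{m}), $\|e^{-C\delta_1|x|}\wt\Psi\|\le C$.

The vectors $\psi^\pm(t)=e^{-tH_0}D\cdot(e_1\pm ie_2)\psi_0$ satisfy $L\psi^\pm=\pm\psi^\pm$. Their norms are $O(e^{-\Lambda t})$, and with a small fixed weight $e^{c|x|}$ their norms are $O(e^{c^2t/2})$. By interpolation, $\|e^{c'|x|}\psi^\pm(t)\|\le Ce^{-\Lambda t/2}$ for some $c'>0$. We may assume that $2C\delta_1<c'$. Differentiating $\langle\psi^\pm(t-t'),\wt\Psi(t')\rangle$ in $t'$ and integrating, we get
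\[
|\langle\psi^\pm(0),\wt\Psi(t)\rangle|\le C(e^{-\Lambda t/2}+\eps).
\]
This is the second estimate in (\ref{adiab}). It also gives $|\dot a_0|\le C\eps(e^{-\Lambda t/2}+\eps)$, which implies the first.
\end{proof}

\begin{lemma}\label{lm:R}
Let $0<\delta<1/10$.

{\rm a)} For all $u$, $\|R(u)\|\le C\eps^{-M}e^{-(S+c\vartheta)/\eps}$.

{\rm b)} For $|u|\le\eps^{(1-\delta)/2}$ there are profiles $g_u$ such that
\[
R(u)=\eps^{3/4-\nu}e^{-S/\eps}\big(\cW_ug_u+O(\eps)\big),\qquad\|g_u\|\le Ce^{-cu^2/\eps},\qquad\|g_u\|_{(2)}\le C\eps^{-2\delta}.
\]

{\rm c)} The limit (\ref{C0}) exists and is positive. With $\cA=-2\pi\kappa^\nu C_0$ and $u=\sqrt\eps\,v$ for fixed $v$,
\[
\big\|\cP_ug_u-\cA Q\,\eps^{-3/4}e^{S/\eps}K(u,u+i\tau_*;\cdot,0)\big\|\to0 .
\]
\end{lemma}

\begin{proof}
Take $\eta_0=(H(u+i\tau_*)-\lambda(u))\eta=H_0\eta+O(\eps)$, so that $\wt\Psi(t_*)=R(u)$. Part a) follows from (\ref{apriori}) at $t_*$ and exchange symmetry. Assume now that $|u|\le\eps^{(1-\delta)/2}$.

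{\it Step 1: localization.} Fix a large $t_0$. For $t\ge t_0$ put
\[
\chi_t=\chi\Big(\frac z{t^{1/2+\delta}}\Big)\chi\Big(\frac{x_2}{t^{1/2+\delta}}\Big),\qquad\Pi(t)=t_0^\nu\exp\int_{t_0}^t\frac{(Z-1)\eps}r\,dt',\qquad w=\frac{\chi_t\wt\Psi}{\Pi}.
\]
Here $r/\eps$ is comparable to $t$, $\Pi$ is comparable to $t^\nu$, and $\Pi(t_*)=(Q+o(1))\eps^{-\nu}$. By (\ref{split}) and (\ref{rot}),
\[
\partial_tw=-\big(k_1+k_2+W+(Z-1)\eps/r\big)w+\mathcal C,
\]
where $\mathcal C$ contains the derivatives of $\chi_t$, and
\[
k_1=\frac{p_1^2}2+I-\eps\omega L_1-\wt E\cdot y_1,\qquad k_2=\Hi-\chi(\eps^{3/4}x_2)\big(\eps\omega L_2+\wt E\cdot y_2\big).
\]
The cutoff in $k_2$ equals $1$ on the support of $w$. On this support, $|W+(Z-1)\eps/r|\le Ct^{-n}$, with $n=3/2-\delta$.

For $p=1,2$, let $\|\cdot\|_p$ be the norm of $L^p(dx_1;L^2(dx_2))$ with the weight $e^{\phi^u(y_1,\tau)/\eps}$. We use the same notation for functions of $x_1$ alone. By (\ref{field}),
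\[
|\phi^u-\phi^0|/\eps\le C(u^2t+|u||z|),\qquad\text{and}\qquad u^2t\le Ct^\delta .
\]
On the support of $\mathcal C$, the Gaussian factor in (\ref{apriori}) is at least $e^{ct^{2\delta}}$, which dominates this difference. Near that support the coefficients of (\ref{rot}) are bounded, except for the Coulomb terms, which Hardy's inequality controls. Local parabolic regularity therefore bounds $\nabla\wt\Psi(t)$ on unit balls by $\wt\Psi$ on slightly larger space-time cylinders. On these, the weights vary by bounded factors. We conclude that $\|\mathcal C\|_p\le Ce^{-ct^{2\delta}}$.

{\it Step 2: the propagators.} The equation $\partial_tw=-k_1w$ has the propagator $\cK(t,t')$ with kernel
\[
K\big(u+i\tau,u+i\tau';\cR_{i\theta(\tau)}x,\cR_{i\theta(\tau')}x'\big),\qquad\tau'=\tau_*-\eps t' .
\]
By the diamagnetic inequality, its modulus is at most the kernel generated by $p^2/2+I-\re\wt E\cdot y-\omega^2|y|^2/2$. By (\ref{HJu}), conjugation with $e^{\phi^u/\eps}$ turns this real equation into
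\[
\partial_tw=\tfrac12\Delta w-\nabla\cdot\big((b^u+\eps qx)w\big)+\tfrac32\eps qw .
\]
Its kernel is a Gaussian with variance comparable to $t-t'$. Hence the weighted kernel of $\cK(t,t')$ is bounded by $C(t-t')^{-3/2}$, and
\begin{equation}\label{K}
\|\cK(t,t')w\|_p\le C\|w\|_p,\qquad\|\cK(t,t')w\|_2\le C(t-t')^{-3/4}\|w\|_1 .
\end{equation}

Let $\bar P=1-|\varphi\rangle\langle\varphi|$. We have $L_2\varphi=0$, and $\langle\varphi,k_2\varphi\rangle=0$ by parity. The off-diagonal blocks of $k_2$ have norm $O(\eps)$. The perturbation in $k_2$ has relative form bound $O(\eps^{1/4})$, so $\re\bar Pk_2\bar P\ge c\bar P$. The propagator of $\bar Pk_2\bar P$ is thus bounded by $e^{-c(t-t')}$.

{\it Step 3: sharp bounds.} Write $w=w_0\otimes\varphi+w_\perp$, with $w_\perp=\bar Pw$. Then
\[
\partial_tw_0=-k_1w_0+\cS,\qquad\partial_tw_\perp=-(k_1+\bar Pk_2\bar P)w_\perp+\cS_\perp .
\]
The sources are supported in $|z|\le t^{1/2+\delta}$ and satisfy
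\begin{align*}
\|\cS\|_p&\le C\big(t^{-n}\|w\|_p+\eps\|w_\perp\|_p+e^{-ct^{2\delta}}\big),\\
\|\cS_\perp\|_p&\le C\big(t^{-n}\|w\|_p+\eps\|w_0\|_p+e^{-ct^{2\delta}}\big).
\end{align*}
The integral of $t^{-n}+\eps$ over $[t_0,t_*]$ is bounded. So Duhamel's formula, (\ref{K}) and Gronwall's inequality give $\|w\|_1\le C$. Using Duhamel's formula again, we obtain successively
\begin{equation}\label{sharp}
\begin{gathered}
\|w_\perp\|_1\le C(t^{-n}+\eps),\qquad\|\cS\|_1\le Ct^{-n},\qquad\|w_0\|_2\le Ct^{-3/4},\\
\|w_\perp\|_2\le C(t^{-n}+\eps)t^{-3/4},\qquad\|\cS\|_2\le Ct^{-n-3/4}.
\end{gathered}
\end{equation}
The third bound uses the second estimate in (\ref{K}). The fourth uses Gronwall's inequality for $e^{ct}\|w_\perp\|_2$.

{\it Step 4: proof of b).} Define $g_u$ by
\[
\eps^{3/4-\nu}e^{-S/\eps}\,\cP_ug_u=\Pi(t_*)\Big(\cK(t_*,t_0)w_0(t_0)+\int_{t_0}^{t_*-1}\cK(t_*,t)\cS(t)\,dt\Big).
\]
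By (\ref{sharp}), $w_\perp(t_*)$ and the omitted integral over $[t_*-1,t_*]$ have $\|\cdot\|_2$ norm $O(\eps^{7/4})$. By (\ref{apriori}), $R(u)$ is $O(\eps^\infty e^{-S/\eps})$ outside the set $\{\chi_{t_*}=1\}$ and its exchange image. As $S^u\ge S+cu^2$, the first two claims of b) follow.

For the last claim, put $\ell=t_*-t=\tau/\eps$ and $z'=x'-r(\tau)e_1/\eps$. The logarithmic gradient of the Volkov kernel is $i$ times the final velocity of the classical path. This gives
\[
\nabla_x\log\cK(t_*,t;x,x')=ip_0-\frac{x-y_0/\eps-\cR_{i\theta(\tau)}z'}\ell+O(|u|\tau),
\]
where the last term does not depend on $x$ or $x'$. We have $|\operatorname{Im}\cR_{i\theta(\tau)}|\le C\tau$ and $|z'|\le C\eps^{-1/2-\delta}$. So, as a function of $x$, the kernel is a Gaussian of variance $\ell$. Its center is within $C\eps^{-1/2-\delta}$ of $Y_\eps(u)/\eps$, and its momentum is within $C\eps^{1/2-\delta}$ of $\dot Y_\eps(u)$. The center is affine in $x'$, with linear part $\operatorname{diag}(\cosh\theta,\cosh\theta,1)$, and the weighted height is at most $C\ell^{-3/2}$.

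After $|\zeta|^2$ or $\Delta_\zeta$ is applied to the profile, the kernel is bounded by $C\eps^{-2\delta}(\eps\ell)^{-1}$ times the same Gaussian with doubled variance. By Young's inequality and (\ref{sharp}),
\[
\|g_u\|_{(2)}\le C\eps^{-2\delta}\Big(1+\eps^{-3/4}\int_{t_0}^{t_*-1}\frac{\min(\ell^{-3/4}t^{-n},\,t^{-n-3/4})}{\eps\ell}\,dt\Big)\le C\eps^{-2\delta}.
\]

{\it Step 5: the amplitude.} Let $u=\sqrt\eps\,v$, and fix $t_1\ge t_0$. By (\ref{K}) and (\ref{sharp}),
\begin{equation}\label{t1}
\|w_0(t_*)-\cK(t_*,t_1)w_0(t_1)\|_2\le C\eps^{3/4}t_1^{1-n}.
\end{equation}
As $\eps\to0$ at fixed $t$, continuous dependence on the field gives $\wt\Psi(t)\to\Psi^0(t)=e^{-tH_0}H_0\eta$. At the same time $\Pi(t)\to t^\nu$, $\phi^u/\eps\to\kappa x_1\cdot e_1$, and $\chi_t\to\chi_t^0$, the cutoff with $z=x_1-\kappa te_1$.

The trajectory $Y$ starts with velocity $i\kappa\cR_{i\theta(\tau_*)}e_1$ and with total energy zero. Differentiating the classical action in its initial point and initial time, we find
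\[
\cK(t_*,t_1;x,x')\big/K(u,u+i\tau_*;x,0)\to e^{\kappa x'\cdot e_1},
\]
uniformly for bounded $x'$ and $\zeta$. Both kernels are Gaussians in $\zeta$ with bounded centers and widths, and their norms are comparable to $\eps^{3/4}e^{-S/\eps}$. Hence $\cK(t_*,t_1)w_0(t_1)$ equals $\cA(t_1)K(u,u+i\tau_*;\cdot,0)$ up to $o(\eps^{3/4}e^{-S/\eps})$, where
\[
\cA(t)=t^{-\nu}\int e^{\kappa x_1\cdot e_1}\varphi(x_2)\,\chi_t^0\,\Psi^0(t)\,dx .
\]
By (\ref{t1}), $\cA(t)$ is Cauchy as $t\to\infty$, and the convergence in c) holds with $\cA=\lim\cA(t)$.

It remains to identify $\cA$. The bounds $\|w\|_1\le C$ and (\ref{apriori}) pass to the limit $\eps\to0$. The first gives
\[
\int e^{\kappa x_1\cdot e_1}\varphi(x_2)\,\chi_t^0\,|\Psi^0(t)|\,dx\le Ct^\nu .
\]
By the second, the same integral with $1-\chi_t^0$ in place of $\chi_t^0$ is $O(e^{-ct^{2\delta}})$. Here, in the region $x_2\cdot e_1>x_1\cdot e_1$, we use (\ref{apriori}) with the electrons exchanged, together with the decay of $\varphi$.

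Now $\int_0^\infty\Psi^0(t)\,dt=\eta-\psi_0$. We test this identity against $\mathbf 1(|x_1|\le R)\,e^{\kappa x_1\cdot e_1}\varphi(x_2)$. The support of $\chi_t^0$ meets the sphere $|x_1|=R$ only when $|\kappa t-R|\le CR^{1/2+\delta}$. Therefore
\[
\frac{2\pi}\kappa\int_0^R\varrho\,e^{\kappa\varrho}\bar\psi(\varrho)\,d\varrho=-\big(\cA+o(1)\big)\frac{(R/\kappa)^{1+\nu}}{1+\nu}.
\]
So the limit (\ref{C0}) exists, and $\cA=-2\pi\kappa^\nu C_0$. It is positive by Lemma \ref{lm:tail} below.
\end{proof}

\subsection{Two facts about the atom}

Lower bounds like the following one are known \cite{AHHM}, and the averaging of the logarithm is a familiar device. We include the short proof.

\begin{lemma}\label{lm:tail}
For large $\varrho$, we have $\bar\psi(\varrho)\ge c\varrho^{\nu-1}e^{-\kappa\varrho}$.
\end{lemma}

\begin{proof}
Put $l=\log(\psi_0/\varphi(x_2))$, and denote the average against $\varphi(x_2)^2dx_2$ by a bar. By Harnack's inequality \cite{Si} and the local energy estimate, $l$ grows at most linearly and $\nabla l$ is uniformly locally square integrable. We may thus divide $H_0\psi_0=0$ by $\psi_0$ and average. By (\ref{split}),
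\[
-\tfrac12\Delta\bar l+I+\overline W=\tfrac12\overline{|\nabla l|^2}\ge\tfrac12|\nabla\bar l|^2 .
\]
Newton's theorem gives $\overline W\le-(Z-1)/|x_1|$. So $e^{\bar l}$ is a positive supersolution for $p^2/2+I-(Z-1)/|x|$. Outside a large ball the maximum principle applies. Hence $e^{\bar l}$ dominates a positive multiple of the decaying radial solution, which behaves like $\varrho^{\nu-1}e^{-\kappa\varrho}$. Finally, $\bar\psi\ge e^{\bar l}$ by Jensen's inequality.
\end{proof}

\begin{lemma}\label{lm:ex}
For $Z=1$ and $Z=2$, the conditions (\ref{range}) imply (\ref{ass}).
\end{lemma}

\begin{proof}
Omitting the factor $e^{\tau^2/2T^2}$ decreases both $a_1+a_2$ and $a_1-a_2$. Hence
\[
\frac{a_1^2-a_2^2}{F^2}\ge\sinh^2\tau_*-\Big(\cosh\tau_*-\frac{\sinh\tau_*}{\tau_*}\Big)^2 .
\]
At $\tau_*=5/4$ the right side exceeds $2.197>1.48^2$. By monotonicity, $\tau_*\le5/4$. Thus $f_1(\tau_*)\le e^{25/1152}\cosh(5/4)\,F<2F$.

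For $Z=1$, Hill \cite{Hi} proved that the ground state is the only eigenstate below the ionization threshold. So $\Lambda=I$, and $S<\Lambda\tau_*$ because $G>0$.

Let $Z=2$. We have $-X_1'(\tau)\ge F\sinh\tau$ and $a_1\le Fe^{\tau_*^2/2T^2}\sinh\tau_*$. Therefore
\[
\frac1{\tau_*a_1^2}\int_0^{\tau_*}X_1'^2\ge e^{-\tau_*^2/T^2}\int_0^1\frac{\sinh^2(\tau_*v)}{\sinh^2\tau_*}\,dv\ge0.264,
\]
since the middle expression decreases in $\tau_*$ and equals $0.2649\ldots$ at $\tau_*=5/4$, $T=6$. Next,
\[
\int_0^{\tau_*}X_2'^2=\tau_*^3\int_0^1\!\!\int_0^1\min(v,v')\big(1-\max(v,v')\big)f_2(\tau_*v)f_2(\tau_*v')\,dv\,dv' .
\]
The derivative of this quantity in $\tau_*$ is $a_2^2$. Since $\tau f_2'\ge f_2$, it follows that $\int X_2'^2\le\tau_*a_2^2/5$. The two bounds give $\bar G\ge0.264\,I$. The standard product trial function gives $I\ge(27/16)^2-2>0.847$. Hence $\bar G>2/9$, and it suffices to show that $\Lambda\ge I-2/9$. Equivalently, we must show that the second spectral value of $H_0+E_0$ is at least $-20/9$.

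We use the projection bound of Bazley \cite{Ba}. Without the repulsion, the spectrum below $-20/9$ consists of the simple eigenvalue $-4$ and the eigenvalue $-5/2$. The eigenspace $\mathcal E$ of $-5/2$ splits into the inequivalent representations ${}^1S,{}^3S,{}^1P,{}^3P$ of rotations and exchange. The expectation of $|x_1-x_2|^2$ is $45/4$ in the $S$ states, and at most $33/4+1/2$ in the $P$ states. Thus $\langle\phi,|x_1-x_2|\phi\rangle\le\sqrt{45}/2<18/5$ for unit vectors $\phi\in\mathcal E$.

By the Cauchy--Schwarz inequality, $|x_1-x_2|^{-1}$ is then at least $5/18$ times the projection onto $\mathcal E$. Since $-5/2+5/18=-20/9$, we have $H_0+E_0\ge-20/9$ as a form on the orthogonal complement of $\varphi\otimes\varphi$. The min-max principle completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ag} S. Agmon, \emph{Lectures on Exponential Decay of Solutions of Second-Order Elliptic Equations}, Princeton University Press, 1982.

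\bibitem{AHHM} R. Ahlrichs, M. Hoffmann-Ostenhof, T. Hoffmann-Ostenhof, J. D. Morgan III, Bounds on the decay of electron densities with screening, Phys. Rev. A 23 (1981), 2106.

\bibitem{Ba} N. W. Bazley, Lower bounds for eigenvalues with application to the helium atom, Phys. Rev. 120 (1960), 144.

\bibitem{BEK} A. W. Bray, S. Eckart, A. S. Kheifets, Keldysh--Rutherford model for the attoclock, Phys. Rev. Lett. 121 (2018), 123201.

\bibitem{Ca} N. Camus et al., Experimental evidence for quantum tunneling time, Phys. Rev. Lett. 119 (2017), 023201.

\bibitem{E} P. Eckle et al., Attosecond ionization and tunneling delay time measurements in helium, Science 322 (2008), 1525.

\bibitem{FKS} A. Fring, V. Kostrykin, R. Schrader, On the absence of bound-state stabilization through short ultra-intense fields, arXiv:quant-ph/9604009.

\bibitem{FPS} J. Fr\"ohlich, A. Pizzo, B. Schlein, Ionization of atoms by intense laser pulses, arXiv:1004.1389.

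\bibitem{Ha} G. A. Hagedorn, Semiclassical quantum mechanics I, Commun. Math. Phys. 71 (1980), 77.

\bibitem{HJ} G. A. Hagedorn, A. Joye, Determination of non-adiabatic scattering wave functions in a Born--Oppenheimer model, Ann. Henri Poincar\'e 6 (2005), 937.

\bibitem{Hi} R. N. Hill, Proof that the H$^-$ ion has only one bound state. Details and extension to finite nuclear mass, J. Math. Phys. 18 (1977), 2316.

\bibitem{JKP} A. Joye, H. Kunz, C.-E. Pfister, Exponential decay and geometric aspect of transition probabilities in the adiabatic limit, Ann. Phys. 208 (1991), 299.

\bibitem{KS} J. Kaushal, O. Smirnova, Nonadiabatic Coulomb effects in strong-field ionization in circularly polarized laser fields, Phys. Rev. A 88 (2013), 013421.

\bibitem{K} L. V. Keldysh, Ionization in the field of a strong electromagnetic wave, Sov. Phys. JETP 20 (1965), 1307.

\bibitem{Kh} A. S. Kheifets, The attoclock and the tunneling time debate, J. Phys. B 53 (2020), 072001.

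\bibitem{KHK} M. Klaiber, K. Z. Hatsagortsyan, C. H. Keitel, Time delay in nonadiabatic tunneling ionization, arXiv:2610.08609.

\bibitem{La} A. S. Landsman et al., Ultrafast resolution of tunneling delay time, Optica 1 (2014), 343.

\bibitem{LM} J.-L. Lions, E. Magenes, \emph{Non-Homogeneous Boundary Value Problems and Applications I}, Springer, 1972, Chapter 3.

\bibitem{NSR} H. Ni, U. Saalmann, J.-M. Rost, Tunneling ionization time resolved by backpropagation, Phys. Rev. Lett. 117 (2016), 023002.

\bibitem{PP} A. M. Perelomov, V. S. Popov, Ionization of atoms in an alternating electric field III, Sov. Phys. JETP 25 (1967), 336.

\bibitem{PPT} A. M. Perelomov, V. S. Popov, M. V. Terent'ev, Ionization of atoms in an alternating electric field I, II, Sov. Phys. JETP 23 (1966), 924; 24 (1967), 207.

\bibitem{Sa} U. S. Sainadh et al., Attosecond angular streaking and tunnelling time in atomic hydrogen, Nature 568 (2019), 75.

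\bibitem{Si} B. Simon, Schr\"odinger semigroups, Bull. Amer. Math. Soc. 7 (1982), 447.

\bibitem{To} L. Torlina et al., Interpreting attoclock measurements of tunnelling times, Nature Phys. 11 (2015), 503; arXiv:1402.5620.

\end{thebibliography}

\end{document}
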